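\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\nnr}{\operatorname{rank}_+}
\newcommand{\degp}{\deg_+}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rp}{\mathbb{R}_{\geq 0}}
\newcommand{\on}{\{-1,1\}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
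\newcommand{\cP}{\mathcal{P}}
\newcommand{\SA}{\mathsf{SA}}
\newcommand{\Ind}{\mathsf{Ind}}
\newcommand{\Acc}{\mathit{Acc}}
\newcommand{\pE}{\tilde{\mathbb{E}}}

\title{Decomposing Rectangles into Juntas and Strongly Exponential\\ Lower Bounds for LP Relaxations of CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every Boolean constraint satisfaction problem (CSP), a gap for the degree-$d$ Sherali-Adams relaxation on $n$ variables gives a $2^{\Omega(d)}$ lower bound on the size of all linear programming relaxations on $O(n)$ variables. The theorem of Kothari, Meka and Raghavendra \cite{KMR17} needed $n^H$ variables for a large constant $H$. As a corollary, linear programs that beat a random assignment for MAX-3SAT or MAX-3XOR have size $2^{\Omega(n)}$. This is optimal, and improves on the recent bound $2^{\Omega(n/\log^2 n)}$ of \cite{KL26}. For MAX-CUT, Sherali-Adams lower bounds now transfer with no loss in the exponent.

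These bounds follow from a lifting theorem for non-negative rank that holds with a gadget of \emph{constant} size and has the optimal dependence on the size of the gadget. The main ingredient is an exact decomposition of every rectangle into conjunctions whose weights decay exponentially with their width. It also yields constant-gadget lifting for nondeterministic communication.
\end{abstract}

\section{Introduction}

Many approximation algorithms work by relaxing a discrete problem to a linear program (LP), and the Sherali-Adams hierarchy \cite{SA90} is the standard way to build stronger and stronger relaxations. This paper asks how much can be gained, for constraint satisfaction problems (CSPs), by using any other linear program.

Chan, Lee, Raghavendra and Steurer \cite{CLRS13} proved that nothing is gained at polynomial size. Kothari, Meka and Raghavendra \cite{KMR17} extended this to weakly exponential size, at the price of a large polynomial increase in the number of variables. We reduce that increase to a constant factor. In particular, beating the ratio $7/8$ for MAX-3SAT or $1/2$ for MAX-3XOR takes an LP of size $2^{\Omega(n)}$, while size $2^n$ suffices to solve these problems exactly.

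The polynomial loss in \cite{KMR17} comes from the size of the gadget in a lifting theorem. Our main technical result is a structure theorem for rectangles in which the gadget does not depend on the number of variables.

\subsection{CSPs, general linear programs, and the Sherali-Adams hierarchy}

A CSP of arity $k$ is specified by a predicate $P:\on^k\to\{0,1\}$. An instance $\cI$ on $n$ variables is a non-empty list of constraints, each of which applies $P$ to $k$ literals.\footnote{Our reduction only renames variables, so it applies equally to problems such as MAX-CUT in which negations are not allowed.} We write $\cI(z)\in[0,1]$ for the fraction of constraints satisfied by $z\in\on^n$, and $\opt(\cI)=\max_z\cI(z)$. The model of linear programs is that of \cite{CLRS13,KMR17}.

\begin{definition}[LP relaxation]
An \emph{LP relaxation} of a CSP on $N$ variables consists of a vector $p_z$ for each $z\in\on^N$, a vector $q_\cI$ for each instance $\cI$, and a polyhedron $\cP$ containing every $p_z$, such that $\langle q_\cI,p_z\rangle=\cI(z)$ for all $\cI$ and $z$. Its \emph{size} is the number of inequalities describing $\cP$; equations are free. For $0\le s\le c\le1$, it achieves a \emph{$(c,s)$-approximation} if $\sup_{p\in\cP}\langle q_\cI,p\rangle\le c$ for every $\cI$ with $\opt(\cI)\le s$.
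\end{definition}

The degree-$d$ Sherali-Adams relaxation, recalled in Section~\ref{sec:sa}, is an LP relaxation of size at most $2^d\binom Nd$. We denote its value on $\cI$ by $\SA_d(\cI)$. Our main theorem turns any gap for this relaxation into a lower bound for all others.

\begin{theorem}\label{thm:csp}
Consider a CSP of arity $k$, and let $0\le s\le c\le 1$, $\eta>0$ and $d\ge k$. Suppose that some instance $\cI$ on $n$ variables has $\opt(\cI)\le s$ and $\SA_d(\cI)\ge c+\eta$. Then, for every $N\ge1200n$, any LP relaxation that achieves a $(c,s)$-approximation on $N$ variables has size at least
\[
\eta^2\left(\frac{N}{300\,n}\right)^{d+1}-1 .
\]
\end{theorem}

At $N=1200n$ the bound is $\eta^24^{d+1}-1$, so even a slack of $\eta=2^{-d/2}$ gives size $2^{\Omega(d)}$. For comparison, \cite[Theorem~1.2]{KMR17} gives size $n^{hd}$ on $N=n^H$ variables, where $h$ is a small constant and $H$ a large one.\footnote{Their proof also uses slack, namely $\eta=1/n$: it ends by ruling out a $(c-1/n,s)$-approximation.} When $d=d(n)\to\infty$, Theorem~\ref{thm:csp} gives that statement for \emph{every} $H>1$ and every $h<H-1$. When $\cI$ and $d$ are fixed, it gives $\Omega(N^{d+1})$, which is the size of the next level of the hierarchy.

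Call $P$ \emph{pairwise independent} if $P^{-1}(1)$ supports a distribution whose coordinates are uniform and pairwise independent. For such predicates, Sherali-Adams gaps persist up to linear degree \cite{Gri01,Sch08,BGMT12}.

\begin{corollary}\label{cor:exp}
Let $P$ be pairwise independent, and fix $|P^{-1}(1)|/2^k<s\le c<1$. The smallest LP relaxation that achieves a $(c,s)$-approximation on $N$ variables has size $2^{\Theta(N)}$. In particular, for every fixed $\epsilon>0$, size $2^{\Omega(N)}$ is needed for integrality gap at most $8/7-\epsilon$ for MAX-3SAT, or at most $2-\epsilon$ for MAX-3XOR.
\end{corollary}

For an arbitrary CSP, the theorem says that the logarithm of the optimal LP size is essentially the Sherali-Adams degree. Fix $s$. Let $R_c(N)$ be the least size of an LP relaxation achieving a $(c,s)$-approximation on $N$ variables, and let $d_c(N)$ be the least degree $d\ge k$ at which Sherali-Adams achieves one.

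\begin{corollary}\label{cor:equiv}
For every CSP of arity $k$, all $s\le c<c+\eta\le1$ and all $N\ge1200k$,
\[
\eta^2\cdot4^{\,d_{c+\eta}(\lfloor N/1200\rfloor)}-4^k\ \le\ R_c(N)\ \le\ (2N)^{d_c(N)} .
\]
\end{corollary}

For example, Charikar, Makarychev and Makarychev \cite{CMM09} give gaps of $2-\epsilon$ for MAX-CUT at degree $n^{\alpha}$ for some $\alpha=\alpha(\epsilon)>0$. The resulting LP lower bound in \cite{KMR17} has exponent $\alpha/H$. Corollary~\ref{cor:equiv} gives $2^{\Omega(N^\alpha)}$, and it does so for whichever $\alpha$ is the true exponent for the hierarchy. An exponent of $1$ is impossible here for small $\epsilon$, since subexponential LPs do beat $1/2$ for MAX-CUT \cite{HST20}.

All of these statements come from a lower bound on the non-negative rank of pattern matrices, which we describe next.

\subsection{Lifting degree to rank with a constant-size gadget}

Since the work of Yannakakis \cite{Yan91}, and its later developments in \cite{FMPTW15,BFPS15}, lower bounds on LP size have been proved through the following quantity.

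\begin{definition}[Non-negative rank]
For a non-negative matrix $M$, $\nnr(M)$ is the least $R\ge1$ such that $M=\sum_{r=1}^Ru_rv_r^{\mathsf T}$ for some non-negative vectors $u_r,v_r$.
\end{definition}

\begin{definition}[Gadgets and pattern matrices]
Let $\cX,\cY$ be finite sets. A matrix $g\in\on^{\cX\times\cY}$ is a \emph{$\gamma$-gadget} if all its rows and columns sum to zero and its spectral norm is at most $\gamma\sqrt{|\cX||\cY|}$. For $f:\on^n\to\R$, the \emph{pattern matrix} $M_f^g$ has rows $x\in\cX^n$, columns $y\in\cY^n$ and entries
\[
M_f^g(x,y)=f\big(g(x_1,y_1),\dots,g(x_n,y_n)\big).
\]
\end{definition}

Our main example is the signed index gadget of Sherstov \cite{She11}. It has $\cX=\on^m$, $\cY=[m]\times\on$ and $\Ind_m(x,(j,\sigma))=\sigma x_j$, and it is an $m^{-1/2}$-gadget.

\begin{definition}[Non-negative degree]
A \emph{$d$-junta} is a function of at most $d$ coordinates, and a \emph{conical $d$-junta} is a sum of non-negative $d$-juntas. For $f:\on^n\to\Rp$, $\degp(f)$ is the least $d\ge0$ for which $f$ is a conical $d$-junta.
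\end{definition}

Norms and expectations are taken under the uniform distribution, so $\|f\|_2^2=\E[f^2]$.

\begin{theorem}[Lifting $\degp$ to $\nnr$]\label{thm:lift}
Let $g$ be a $\gamma$-gadget with $\gamma\le1/24$. For every $n$, every $f:\on^n\to\Rp$ with $\|f\|_2\le1$, and every $0<\eta\le1$,
\[
\nnr(M_f^g)\ \ge\ \eta^2\cdot(12\gamma)^{-2\degp(f+\eta)} .
\]
In particular, $\nnr(M_f^{\Ind_m})\ge\eta^2(m/144)^{\degp(f+\eta)}$ for all $m\ge576$.
\end{theorem}

The inner-product gadget on $t$ bits used in \cite{KMR17} contains a $2^{-(t-2)/2}$-gadget as a submatrix (Section~\ref{sec:notation}). For that gadget we therefore get
\[
\nnr(M_f^g)\ge\eta^2\cdot2^{(t-10)\degp(f+\eta)}\qquad\text{for all }t\ge12 .
\]
The bound in \cite[Theorem~1.7]{KMR17} is $2^{\Omega(t)(\degp(f+\eta)-8\deg f)}$, and it requires $t\ge C\log n$ and $\eta\ge1/n$.\footnote{They normalize by $\E[f]=1$. Since $\|f\|_2\le e^{\deg f}\|f\|_1$ \cite[Theorem~9.22]{OD14}, changing to their normalization costs our bound a factor of at most $e^{2\deg f}$.}

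In the other direction, there is the easy upper bound
\begin{equation}\label{eq:upper}
\nnr(M_f^g)\le\binom{n}{\degp(f)}\,|\cY|^{\degp(f)} .
\end{equation}
So the dependence on $m$ in Theorem~\ref{thm:lift} is exactly right.

\begin{corollary}\label{cor:tight}
For every fixed $f:\on^n\to\Rp$, $\nnr(M_f^{\Ind_m})=\Theta_f\big(m^{\degp(f)}\big)$ as $m\to\infty$.
\end{corollary}

\subsection{Previous work: Sherali-Adams versus sum-of-squares}

The first theorem comparing general LPs with Sherali-Adams is in \cite{CLRS13}, where a gap at a fixed degree $d$ rules out size $N^{d/2}$; see \cite[Section~7]{LRS15} for a sharper bound in that regime. To our knowledge, \cite{KMR17} has remained the strongest such theorem for large $d$.

Recent progress has come from semidefinite programs (SDPs), which include LPs. Improving on Lee, Raghavendra and Steurer \cite{LRS15}, Kothari and Lin \cite{KL26} show that a \emph{sum-of-squares} gap at degree $d$ on $n$ variables forces SDPs on $N$ variables to have size at least $2^{-O(n)}(N/(kn\log^2d))^{d/8}$. They deduce a bound of $2^{\Omega(N/\log^2N)}$ for pairwise independent predicates, the best that we know to have been stated in the setting of Corollary~\ref{cor:exp}. We remove the logarithmic factors for LPs, and make no claim about SDPs. Their theorem does not apply to gaps that hold for Sherali-Adams alone, such as the factor $2$ for MAX-CUT. For polynomial $N$, it also needs $d$ to be nearly linear in $n$.

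The work closest to ours in method is OpenAI's proof that the perfect matching polytope has no subexponential semidefinite lift \cite{Ope26}. It also uses gadgets of constant size, and processes them one at a time while tracking a second-moment potential. Together with linear-degree sum-of-squares lower bounds, its smoothing theorem plausibly gives another route to Corollary~\ref{cor:exp}, even for SDPs, although we have not seen this written down. However, it produces sums of squares rather than conical juntas, and it loses a factor of $2^{O(n)}$. Theorems~\ref{thm:csp} and~\ref{thm:lift} need conical juntas, and for $d=o(n)$ they cannot afford such a loss.

\subsection{Applications in communication complexity}

G\"o\"os, Lovett, Meka, Watson and Zuckerman \cite{GLMWZ16} introduced the approximation of rectangles by conical juntas. They used it to lift several query measures to communication, with a gadget on $\Theta(\log n)$ bits. Gadgets of constant size are known to suffice for some other measures, such as approximate degree \cite{She11} and critical block sensitivity \cite{GP18}. For nondeterministic communication, Pabbaraju \cite{Pab26} recently obtained constant-gadget lifting for one specially structured family of functions. We obtain it for all functions.

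For a partial function $f:\on^n\to\{0,1,*\}$, a \emph{certificate} for $z\in f^{-1}(1)$ is a set of coordinates on which no point of $f^{-1}(0)$ agrees with $z$. Let $\mathsf C_1(f)$ be the maximum over $z\in f^{-1}(1)$ of the least size of a certificate for $z$.

\begin{theorem}\label{thm:comm}
Let $g$ be a $\gamma$-gadget with $\gamma\le1/24$.
\begin{enumerate}
\item Let $f:\on^n\to\{0,1,*\}$ take the value $1$ somewhere. Covering the $1$-entries of $M_f^g$ by rectangles that contain no $0$-entry takes at least $(12\gamma)^{-\mathsf C_1(f)}\ge2^{\mathsf C_1(f)}$ rectangles.
\item Let $f:\on^n\to[0,1]$, and let $M$ be a non-negative matrix whose entries are within $\epsilon\le1$ of those of $M_f^g$. For every $d\ge0$ there is a conical $d$-junta $h$ with
\[
\|f-h\|_\infty\le\epsilon+2\sqrt{\nnr(M)}\,(12\gamma)^{d+1}.
\]
\end{enumerate}
\end{theorem}

\section{Proof overview}

In the rest of the paper, $g$ is a $\gamma$-gadget with $\gamma\le1/24$, and
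\[
\lambda=\frac1{6\gamma}\ge4,\qquad\text{so that}\qquad\frac2\lambda=12\gamma\le\frac12 .
\]
We write $G(x,y)=(g(x_1,y_1),\dots,g(x_n,y_n))$ for $x\in\cX^n$ and $y\in\cY^n$.

\subsection{From non-negative rank to non-negative degree}

As in \cite{KMR17}, the proof of Theorem~\ref{thm:lift} passes through a relaxed notion of conical junta. Theirs allows multiplicative and additive errors. Ours allows no error, but permits wide conjunctions at an exponential price.

For $\ell\in\{-1,0,1\}^n$, let $|\ell|$ be the number of non-zero entries of $\ell$, and let
\[
C_\ell(z)=\prod_{i=1}^n(1+\ell_iz_i).
\]
This \emph{conjunction} equals $2^{|\ell|}$ if $z$ agrees with every non-zero entry of $\ell$, and equals $0$ otherwise.

\begin{definition}[Weight]
A function $f:\on^n\to\Rp$ has \emph{weight at most $W$} if there are coefficients $w_\ell\ge0$ such that
\[
f=\sum_{\ell}w_\ell\,C_\ell\qquad\text{and}\qquad\sum_\ell w_\ell\,\lambda^{|\ell|}\le W .
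\]
\end{definition}

For a matrix $M$ indexed by $\cX^n\times\cY^n$, let $\overline M(z)$ be the average of $M$ over $G^{-1}(z)$. Thus $\overline{M_f^g}=f$. The first step is that small non-negative rank forces small weight.

\begin{lemma}[Rank to weight]\label{lem:rank-weight}
For every non-negative matrix $M$ indexed by $\cX^n\times\cY^n$, the function $\overline M$ has weight at most $\sqrt{\nnr(M)}\cdot\|M\|_2$, where $\|M\|_2^2=\E_{x,y}[M(x,y)^2]$.
\end{lemma}

The second step is that, for a polynomial of low degree, the wide conjunctions can be traded for a small additive constant.

\begin{lemma}[Weight to degree]\label{lem:weight-degree}
If $f$ has weight at most $W$ and $d\ge\deg(f)$, then $f+W(2/\lambda)^{d+1}$ is a conical $d$-junta.
\end{lemma}

\subsection{Writing rectangles as conical juntas}

Lemma~\ref{lem:rank-weight} reduces to the case of a single \emph{rectangle} $uv^{\mathsf T}$, where $u:\cX^n\to\Rp$ and $v:\cY^n\to\Rp$. Following \cite{GLMWZ16,KMR17}, we write $\Acc_{u,v}=\overline{uv^{\mathsf T}}$. Since $G(x,y)$ is uniform for uniform $x$ and $y$,
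\begin{equation}\label{eq:acc}
\Acc_{u,v}(z)=\E_{x,y}\Big[u(x)\,v(y)\prod_{i=1}^n\big(1+z_i\,g(x_i,y_i)\big)\Big].
\end{equation}

\begin{theorem}[Junta decomposition]\label{thm:junta}
For every $n$ and all $u:\cX^n\to\Rp$ and $v:\cY^n\to\Rp$, the function $\Acc_{u,v}$ has weight at most $\|u\|_2\|v\|_2$.
\end{theorem}

A \emph{signed} version of this statement is easy. The spectral computation behind the pattern matrix method \cite{She11} gives $\sum_S\gamma^{-|S|}|\widehat{\Acc_{u,v}}(S)|\le\|u\|_2\|v\|_2$. The content of Theorem~\ref{thm:junta} is that the same decay can be achieved with non-negative coefficients.

The arguments of \cite{GLMWZ16,KMR17} obtain non-negativity by splitting the rectangle into pseudorandom pieces. On each piece, the Fourier coefficients of order $j$ are at most $\epsilon^j$, with $\epsilon$ polynomially small in the size of the gadget. Summing these errors over all sets of coordinates forces $\epsilon<1/n$, and hence a large gadget. Our proof has no such sum.

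\subsection{Decomposing a single coordinate}

We prove Theorem~\ref{thm:junta} by induction on $n$, in the way that hypercontractive inequalities are derived from their one-coordinate case (see \cite[Chapters~9--10]{OD14}). The induction needs a one-coordinate decomposition in which each side computes its factors without seeing the other side.

\begin{theorem}[One-coordinate decomposition]\label{thm:local}
There are a finite set $\cJ$, labels $\sigma_j\in\{-1,0,1\}$, and maps $\phi_j:\Rp^{\cX}\to\Rp$ and $\psi_j:\Rp^{\cY}\to\Rp$ for $j\in\cJ$, such that for all $a\in\Rp^\cX$, $b\in\Rp^\cY$ and $z\in\on$,
\begin{equation}\label{eq:local-id}
\E_{x,y}\big[a(x)\,b(y)\,(1+z\,g(x,y))\big]=\sum_{j\in\cJ}(1+\sigma_jz)\,\phi_j(a)\,\psi_j(b),
\end{equation}
and
\begin{equation}\label{eq:local-cost}
\sum_{j\in\cJ}\lambda^{|\sigma_j|}\phi_j(a)^2\le\|a\|_2^2,\qquad\qquad\sum_{j\in\cJ}\lambda^{|\sigma_j|}\psi_j(b)^2\le\|b\|_2^2 .
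\end{equation}
\end{theorem}

The maps are non-linear, and there is no constant factor in \eqref{eq:local-cost}. The latter is essential, because any such factor would be raised to the power $n$.

Here is the idea. Let $\bar a$ and $\bar b$ be the means of $a$ and $b$. The left side of \eqref{eq:local-id} is $\bar a\bar b$ plus $z$ times a correlation, and the budget $\|a\|_2^2$ is $\bar a^2+\Var(a)$. So the correlation has to be paid for out of the variances. Suppose for simplicity that it is a single product $AB$, where $A$ depends on $a$ and $B$ on $b$, with $|A|\le\bar a$ and $|B|\le\bar b$. Adding $|A||B|$ to $zAB$ gives a non-negative multiple of $1+z$ or $1-z$. We must then subtract $|A||B|$ from the main term, and we do this by perturbing its two factors in opposite directions:
\[
\bar a\bar b-|A||B|=\tfrac12(\bar a+|A|)(\bar b-|B|)+\tfrac12(\bar a-|A|)(\bar b+|B|).
\]
All factors are non-negative, and their second moments exceed $\bar a^2$ and $\bar b^2$ by only $A^2$ and $B^2$. The actual proof applies a version of this identity to an average of products.

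\subsection{Organization}

The proof is given from the top down. After the preliminaries, Section~\ref{sec:lift} derives Theorems~\ref{thm:lift} and~\ref{thm:comm} from Theorem~\ref{thm:junta}. Section~\ref{sec:junta} derives Theorem~\ref{thm:junta} from Theorem~\ref{thm:local}, which is proved in Section~\ref{sec:local}. Section~\ref{sec:csp} contains the proofs of Theorem~\ref{thm:csp} and its corollaries.

\section{Preliminaries}

\subsection{Basic notation}\label{sec:notation}

\begin{enumerate}
\item For a real function $a$ on a finite set, $\bar a=\E[a]$ and $\Var(a)=\|a\|_2^2-\bar a^2$. For $r\in\R$, $(r)_+=\max(r,0)$.
\item For $S\subseteq[n]$, $\chi_S(z)=\prod_{i\in S}z_i$. The Fourier expansion of $f:\on^n\to\R$ is $f=\sum_S\hat f(S)\chi_S$, and $\deg(f)$ is the degree of this polynomial. A conical $d$-junta has degree at most $d$.
\item The conjunction $C_\ell$ is a non-negative $|\ell|$-junta, and $\|C_\ell\|_\infty=\sum_S|\hat C_\ell(S)|=2^{|\ell|}$. If $\sum_\ell w_\ell\lambda^{|\ell|}\le W$ with $w_\ell\ge0$, then for every $D\ge0$,
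\begin{equation}\label{eq:tail}
\sum_{|\ell|\ge D}w_\ell\,2^{|\ell|}\le W\,(2/\lambda)^D .
\end{equation}
\item The spectral condition on a $\gamma$-gadget says that, for every $a:\cX\to\R$,
\begin{equation}\label{eq:spectral}
\E_y\Big[\big(\E_x[a(x)g(x,y)]\big)^2\Big]\le\gamma^2\|a\|_2^2 .
\end{equation}
\item The rows and columns of $\Ind_m$ sum to zero. For this gadget the left side of \eqref{eq:spectral} is $\frac1m\sum_j\hat a(\{j\})^2\le\frac1m\|a\|_2^2$, so it is an $m^{-1/2}$-gadget.
\item The gadget of \cite{KMR17} is $(-1)^{x_1+y_1+\sum_ix_iy_i}$ for $x,y\in\{0,1\}^t$. Fixing $x_1=0$ and $y_2=1$ leaves $(-1)^{x_2+y_1}(-1)^{\sum_{i\ge3}x_iy_i}$. This is the tensor product of a balanced $2\times2$ sign matrix of rank one with a Hadamard matrix, so it is a $2^{-(t-2)/2}$-gadget. Passing to a submatrix cannot increase non-negative rank.
\end{enumerate}

\subsection{The Sherali-Adams relaxation}\label{sec:sa}

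\begin{definition}
Let $k\le d\le n$. A \emph{degree-$d$ pseudoexpectation} is a linear functional $\pE$ on the functions $\on^n\to\R$ of degree at most $d$, such that $\pE[1]=1$ and $\pE[h]\ge0$ for every non-negative $d$-junta $h$. For an instance $\cI$ of arity $k$, $\SA_d(\cI)$ is the maximum of $\pE[\cI]$ over all such functionals. For $d>n$ we set $\SA_d=\SA_n$.
\end{definition}

It is enough to impose $\pE[C_\ell]\ge0$ for the $2^d\binom nd$ conjunctions with $|\ell|=d$. So this is an LP relaxation of size at most $2^d\binom nd$, in which $p_z$ is evaluation at $z$. At $d=n$ it is exact. Since $1-\cI$ is a conical $k$-junta, $\SA_d(\cI)\le1$ always holds.

\section{From Rectangles to the Non-negative Rank of Lifted Matrices}\label{sec:lift}

This section assumes Theorem~\ref{thm:junta}. We first show how Lemmas~\ref{lem:rank-weight} and~\ref{lem:weight-degree} give the lifting theorem, and then prove them.

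\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Let $R=\nnr(M_f^g)$ and $D=\degp(f+\eta)$. If $D=0$ the claim holds because $R\ge1$, so assume $D\ge1$. Note that $D\ge\deg(f)$.

Suppose first that $D>\deg(f)$. Since $G(x,y)$ is uniform, $\|M_f^g\|_2=\|f\|_2\le1$. By Lemma~\ref{lem:rank-weight}, $f$ has weight at most $\sqrt R$. By Lemma~\ref{lem:weight-degree} with $d=D-1$, the function $f+\sqrt R\,(12\gamma)^D$ is a conical $(D-1)$-junta. The function $f+\eta$ is not, and adding a non-negative constant preserves conical juntas. Hence $\sqrt R\,(12\gamma)^D>\eta$, as required.

If $D=\deg(f)$, ordinary rank suffices. Let $\mathbf 1$ be the all-ones $\cX\times\cY$ matrix. Then $M_f^g=\sum_T\hat f(T)\,g_T$, where $g_T$ is the tensor product with $g$ in the positions of $T$ and $\mathbf 1$ elsewhere. Let $\Pi$ be the $\cX\times\cX$ matrix with all entries $1/|\cX|$, so that $\Pi g=0$ and $\Pi\mathbf 1=\mathbf 1$. Choose $S$ with $|S|=D$ and $\hat f(S)\ne0$. Multiply $M_f^g$ on the left by the tensor product with $I-\Pi$ in the positions of $S$ and $\Pi$ elsewhere. The result is $\hat f(S)\,g_S$, and so $R\ge\rank(g_S)=\rank(g)^D$. The squared singular values of $g$ sum to $|\cX||\cY|$, and each is at most $\gamma^2|\cX||\cY|$. Thus $\rank(g)\ge\gamma^{-2}$ and $R\ge\gamma^{-2D}$, which is more than we need.
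\end{proof}

\begin{proof}[Proof of \eqref{eq:upper} and Corollary~\ref{cor:tight}]
Let $D=\degp(f)$, and write $f=\sum_{|S|=D}h_S$ with $h_S\ge0$ depending only on the coordinates in $S$. The column $y$ of $M_{h_S}^g$ depends only on $y_S$, so this matrix has non-negative rank at most $|\cY|^D$. Summing over $S$ gives \eqref{eq:upper}, and with it the upper bound in the corollary.

For the lower bound we may assume $D\ge1$ and scale $f$ so that $\|f\|_2\le1$. The cone of conical $(D-1)$-juntas is generated by finitely many conjunctions, so it is closed. Hence $\degp(f+\eta)=D$ for some $\eta\in(0,1]$ that depends only on $f$, and Theorem~\ref{thm:lift} applies.
\end{proof}

\subsection{Small rank implies small weight}

\begin{proof}[Proof of Lemma~\ref{lem:rank-weight}]
Write $M=\sum_{r=1}^Ru_rv_r^{\mathsf T}$ with $R=\nnr(M)$ and $u_r,v_r\ge0$. Then $\overline M=\sum_r\Acc_{u_r,v_r}$. By Theorem~\ref{thm:junta}, this function has weight at most $\sum_r\|u_r\|_2\|v_r\|_2$. Because all terms are non-negative,
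\[
\sum_r\|u_r\|_2^2\|v_r\|_2^2=\E_{x,y}\Big[\sum_r\big(u_r(x)v_r(y)\big)^2\Big]\le\E_{x,y}\Big[\Big(\sum_ru_r(x)v_r(y)\Big)^2\Big]=\|M\|_2^2 .
\]
Cauchy--Schwarz now gives $\sum_r\|u_r\|_2\|v_r\|_2\le\sqrt R\,\|M\|_2$.
\end{proof}

\subsection{Small weight implies small non-negative degree}

\begin{proof}[Proof of Lemma~\ref{lem:weight-degree}]
Take an expansion $f=\sum_\ell w_\ell C_\ell$ of weight at most $W$, and split it as $f=h+e$, where $h$ collects the terms with $|\ell|\le d$. Then $h$ is a conical $d$-junta. Both $f$ and $h$ have degree at most $d$, and therefore so does $e$. Let $\delta=W(2/\lambda)^{d+1}$. By \eqref{eq:tail},
\[
\sum_S|\hat e(S)|\le\sum_{|\ell|\ge d+1}w_\ell\,2^{|\ell|}\le\delta .
\]
It follows that
\[
e+\delta=\Big(\delta-\sum_S|\hat e(S)|\Big)+\sum_{|S|\le d}|\hat e(S)|\,\big(1+\sgn(\hat e(S))\,\chi_S\big)
\]
is a conical $d$-junta. Adding $h$ completes the proof.
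\end{proof}

\subsection{Covers and approximate factorizations}

\begin{proof}[Proof of Theorem~\ref{thm:comm}]
For the first part, consider a cover by $R$ rectangles, and let $u_r,v_r$ be the $0/1$ indicators of the two sides of the $r$-th one. Put $F=\sum_r\Acc_{u_r,v_r}$. Then $F\ge1$ on $f^{-1}(1)$ and $F=0$ on $f^{-1}(0)$. Since $\|u_r\|_2\|v_r\|_2\le1$, Theorem~\ref{thm:junta} gives an expansion $F=\sum_\ell w_\ell C_\ell$ of weight at most $R$.

Let $z\in f^{-1}(1)$ attain $\mathsf C_1(f)$. Every $C_\ell$ with $w_\ell>0$ vanishes on $f^{-1}(0)$. If also $C_\ell(z)>0$, then the support of $\ell$ is a certificate for $z$, so $|\ell|\ge\mathsf C_1(f)$. By \eqref{eq:tail}, $1\le F(z)\le R\,(12\gamma)^{\mathsf C_1(f)}$.

For the second part, averaging over $G^{-1}(z)$ gives $\|\overline M-f\|_\infty\le\epsilon$. Also $\|M\|_2\le2$, so by Lemma~\ref{lem:rank-weight} the function $\overline M$ has an expansion of weight at most $2\sqrt{\nnr(M)}$. Let $h$ be the sum of its terms with $|\ell|\le d$. Then \eqref{eq:tail} gives $\|\overline M-h\|_\infty\le2\sqrt{\nnr(M)}\,(12\gamma)^{d+1}$.
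\end{proof}

\section{The Junta Decomposition Theorem}\label{sec:junta}

This section assumes Theorem~\ref{thm:local}.

\begin{proof}[Proof of Theorem~\ref{thm:junta}]
We use induction on $n$. For $n=0$, both $u$ and $v$ are non-negative numbers, and $\Acc_{u,v}=uv$ is a multiple of the empty conjunction.

Let $n\ge1$, and write $x=(x_1,x')$, $y=(y_1,y')$ and $z=(z_1,z')$. For $j\in\cJ$, define non-negative functions on $\cX^{n-1}$ and $\cY^{n-1}$ by
\[
u_j(x')=\phi_j\big(u(\cdot,x')\big),\qquad v_j(y')=\psi_j\big(v(\cdot,y')\big).
\]
For each fixed $x'$ and $y'$, the identity \eqref{eq:local-id} with $a=u(\cdot,x')$ and $b=v(\cdot,y')$ reads
\[
\E_{x_1,y_1}\big[u(x_1,x')\,v(y_1,y')\,(1+z_1g(x_1,y_1))\big]=\sum_{j}(1+\sigma_jz_1)\,u_j(x')\,v_j(y').
\]
Multiply by $\prod_{i\ge2}(1+z_ig(x_i,y_i))$ and average over $x'$ and $y'$. By \eqref{eq:acc},
\[
\Acc_{u,v}(z)=\sum_j(1+\sigma_jz_1)\,\Acc_{u_j,v_j}(z').
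\]
By the induction hypothesis, $\Acc_{u_j,v_j}$ has weight at most $\|u_j\|_2\|v_j\|_2$. Multiplying by $1+\sigma_jz_1$ turns $C_{\ell'}$ into $C_{(\sigma_j,\ell')}$, and so multiplies the weight by $\lambda^{|\sigma_j|}$. Therefore $\Acc_{u,v}$ has weight at most
\[
\sum_j\lambda^{|\sigma_j|}\|u_j\|_2\|v_j\|_2\le\Big(\sum_j\lambda^{|\sigma_j|}\|u_j\|_2^2\Big)^{1/2}\Big(\sum_j\lambda^{|\sigma_j|}\|v_j\|_2^2\Big)^{1/2}.
\]
Finally, averaging \eqref{eq:local-cost} over $x'$ gives
\[
\sum_j\lambda^{|\sigma_j|}\|u_j\|_2^2=\E_{x'}\Big[\sum_j\lambda^{|\sigma_j|}\phi_j\big(u(\cdot,x')\big)^2\Big]\le\E_{x'}\big[\|u(\cdot,x')\|_2^2\big]=\|u\|_2^2,
\]
and the same argument applies to $v$.
\end{proof}

\section{Decomposition of a Single Coordinate}\label{sec:local}

We now prove Theorem~\ref{thm:local}. In this section $x$ ranges over $\cX$ and $y$ over $\cY$. We split the left side of \eqref{eq:local-id} into a part that reads $z$ and a part that does not, and factor each of them separately.

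\subsection{Splitting the correlation}

Given $a\in\Rp^\cX$ and $b\in\Rp^\cY$, let $\theta$ be the smallest minimizer of $r\mapsto\E_y|b(y)-r|$, which is a median of $b$. Define
\[
A_y=\E_x[a(x)g(x,y)],\qquad B_y=b(y)-\theta .
\]
The numbers $A_y$ depend only on $a$, and the numbers $B_y$ only on $b$.

\begin{lemma}\label{lem:AB}
The following hold.
\begin{enumerate}
\item $|A_y|\le\bar a$ for every $y$, and $\E_y[A_y^2]\le\gamma^2\Var(a)$.
\item $\E_y|B_y|\le\bar b$, and $\E_y[B_y^2]\le2\Var(b)$.
\item $\E_{x,y}[a(x)b(y)g(x,y)]=\E_y[A_yB_y]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|A_y|\le\bar a$ because $a\ge0$ and $|g|=1$. The columns of $g$ sum to zero, so replacing $a$ by $a-\bar a$ does not change $A_y$. Applying \eqref{eq:spectral} to $a-\bar a$ completes the first item.

Comparing $\theta$ with $r=0$ gives $\E|B_y|\le\E|b(y)|=\bar b$. Comparing it with $r=\bar b$ gives
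\[
|\bar b-\theta|\le\E_y|b(y)-\theta|\le\E_y|b(y)-\bar b|\le\sqrt{\Var(b)} .
\]
Hence $\E[B_y^2]=\Var(b)+(\bar b-\theta)^2\le2\Var(b)$.

The rows of $g$ sum to zero, so $\E_y[A_y]=0$. Thus $\E_y[A_yB_y]=\E_y[A_yb(y)]$, which is the third item.
\end{proof}

Let $K=\E_y\big[|A_y||B_y|\big]$. By the third item,
\begin{equation}\label{eq:split}
\E_{x,y}\big[a(x)b(y)(1+zg(x,y))\big]=\big(K+z\E_y[A_yB_y]\big)+\big(\bar a\bar b-K\big).
\end{equation}

\subsection{The terms that read $z$}

Let $\cJ_1=\cY\times\on\times\on$. For $j=(y,\xi,\zeta)\in\cJ_1$, set
\[
\sigma_j=\xi\zeta,\qquad\phi_j(a)=\sqrt{\frac{8\lambda}{|\cY|}}\,(\xi A_y)_+,\qquad\psi_j(b)=\frac{(\zeta B_y)_+}{\sqrt{8\lambda|\cY|}} .
\]

\begin{lemma}\label{lem:query}
We have $\sum_{j\in\cJ_1}(1+\sigma_jz)\phi_j(a)\psi_j(b)=K+z\E_y[A_yB_y]$. Moreover,
\[
\lambda\sum_{j\in\cJ_1}\phi_j(a)^2\le\tfrac12\Var(a),\qquad\lambda\sum_{j\in\cJ_1}\psi_j(b)^2\le\tfrac12\Var(b).
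\]
\end{lemma}

\begin{proof}
For real $r$, summing over $\xi\in\on$ gives $\sum_\xi(\xi r)_+=|r|$, $\sum_\xi\xi(\xi r)_+=r$ and $\sum_\xi(\xi r)_+^2=r^2$. The first two identities give
\[
\sum_{\xi,\zeta}(1+\xi\zeta z)(\xi A_y)_+(\zeta B_y)_+=|A_y||B_y|+zA_yB_y,
\]
and averaging over $y$ proves the first claim. The third identity, Lemma~\ref{lem:AB} and $\lambda\gamma=1/6$ give
\[
\lambda\sum_{j\in\cJ_1}\phi_j(a)^2=16\lambda^2\,\E_y[A_y^2]\le\tfrac49\Var(a),\qquad
\lambda\sum_{j\in\cJ_1}\psi_j(b)^2=\tfrac14\E_y[B_y^2]\le\tfrac12\Var(b).\qedhere
\]
\end{proof}

\subsection{The terms that do not read $z$}

It remains to factor $\bar a\bar b-K$. We do this with two non-negative random variables whose means are $\bar a$ and $\bar b$ and whose covariance is $-K$.

\begin{lemma}\label{lem:noquery}
There are a finite set $\cJ_0$ and maps $\phi_j:\Rp^\cX\to\Rp$ and $\psi_j:\Rp^\cY\to\Rp$ for $j\in\cJ_0$, such that for all $a$ and $b$ we have $\sum_{j\in\cJ_0}\phi_j(a)\psi_j(b)=\bar a\bar b-K$ and
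\[
\sum_{j\in\cJ_0}\phi_j(a)^2\le\bar a^2+\tfrac12\Var(a),\qquad\sum_{j\in\cJ_0}\psi_j(b)^2\le\bar b^2+\tfrac12\Var(b).
\]
\end{lemma}

\begin{proof}
Let $\alpha_y=|A_y|/\bar a$, with $\alpha_y=0$ if $\bar a=0$, and let $\beta_y=|B_y|$. Write $\bar\alpha$ and $\bar\beta$ for their means over $y$. In all cases $\bar a\,\alpha_y=|A_y|$. By Lemma~\ref{lem:AB}, $0\le\alpha_y\le1$ and $\bar\beta\le\bar b$.

\medskip\noindent\emph{One sample.} Let $\omega$ equal a special symbol $\bot$ with probability $1/2$, and a uniformly random $y\in\cY$ otherwise. Define $U(\omega)$ and $V(\omega)$ by
\begin{align*}
U(y)&=1-\alpha_y, & V(y)&=\bar b-\bar\beta+2\beta_y,\\
U(\bot)&=1+\bar\alpha, & V(\bot)&=\bar b-\bar\beta .
\end{align*}
Both are non-negative. The function $U$ depends only on $a$, and $V$ only on $b$. Their means are $\E[U]=1$ and $\E[V]=\bar b$, and
\begin{equation}\label{eq:UV}
\E[UV]=(\bar b-\bar\beta)\E[U]+\tfrac12\E_y\big[(1-\alpha_y)\cdot2\beta_y\big]=\bar b-\E_y[\alpha_y\beta_y].
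\end{equation}
Let $\tau=\E_y[\alpha_y^2]\in[0,1]$. Then
\begin{equation}\label{eq:varUV}
\Var(U)=\tfrac12\tau+\tfrac12\bar\alpha^2\le\tau,\qquad\Var(V)\le\E\big[(V-\bar b+\bar\beta)^2\big]=2\E_y[B_y^2]\le4\Var(b).
\end{equation}

\medskip\noindent\emph{Eight samples.} The pair $(\bar aU,V)$ has the right means and covariance, but the variance of $V$ may be too large. Averaging independent copies of $V$ reduces it. To keep the covariance unchanged, we \emph{multiply} the corresponding copies of $U$. Let $\omega_1,\dots,\omega_8$ be independent copies of $\omega$, and put
\[
\Phi=\bar a\prod_{i=1}^8U(\omega_i),\qquad\Psi=\frac18\sum_{i=1}^8V(\omega_i).
\]
By independence, $\E[U]=1$ and \eqref{eq:UV},
\[
\E[\Phi\Psi]=\bar a\,\E[UV]=\bar a\bar b-K .
\]
By \eqref{eq:varUV},
\[
\E[\Psi^2]=\bar b^2+\tfrac18\Var(V)\le\bar b^2+\tfrac12\Var(b).
\]
Convexity gives $(1+\tau)^8\le1+255\tau$ for $\tau\in[0,1]$. Using \eqref{eq:varUV} and Lemma~\ref{lem:AB}, we get
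\[
\E[\Phi^2]\le\bar a^2(1+\tau)^8\le\bar a^2+255\,\E_y[A_y^2]\le\bar a^2+255\gamma^2\Var(a)\le\bar a^2+\tfrac12\Var(a),
\]
where the last step uses $\gamma^2\le1/576$.

To finish, let $\cJ_0=(\cY\cup\{\bot\})^8$, and let $\pi$ be the law of $(\omega_1,\dots,\omega_8)$, which does not depend on $a$ or $b$. Take $\phi_j(a)=\sqrt{\pi(j)}\,\Phi(j)$ and $\psi_j(b)=\sqrt{\pi(j)}\,\Psi(j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $\cJ$ be the disjoint union of $\cJ_0$ and $\cJ_1$, with $\sigma_j=0$ for $j\in\cJ_0$. The identity \eqref{eq:local-id} follows from \eqref{eq:split} and Lemmas~\ref{lem:query} and~\ref{lem:noquery}. Adding the bounds in the two lemmas gives
\[
\sum_{j\in\cJ}\lambda^{|\sigma_j|}\phi_j(a)^2\le\bar a^2+\Var(a)=\|a\|_2^2,
\]
and likewise for $b$. This is \eqref{eq:local-cost}.
\end{proof}

\section{From Non-negative Rank to LP Lower Bounds for CSPs}\label{sec:csp}

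We pass from pattern matrices to linear programs by the planting argument of \cite{CLRS13,KMR17}, combined with the factorization theorem of \cite{Yan91}. We include the short proof.

\begin{lemma}\label{lem:plant}
Let $\cI$ be an instance on $n$ variables with $\opt(\cI)\le s\le c$, and let $f=c-\cI$. If an LP relaxation of size $R$ achieves a $(c,s)$-approximation on $N\ge n|\cY|$ variables, then $\nnr(M_f^g)\le R+1$.
\end{lemma}

\begin{proof}
Index $n|\cY|$ of the $N$ variables by $[n]\times\cY$. For $y\in\cY^n$, let $\cI_y$ be the instance obtained from $\cI$ by renaming each variable $i$ as $(i,y_i)$. Then $\opt(\cI_y)=\opt(\cI)\le s$. For $x\in\cX^n$, let $\tilde x\in\on^N$ give the variable $(i,y')$ the value $g(x_i,y')$ for each $y'\in\cY$, and give all remaining variables the value $1$. Then
\[
c-\cI_y(\tilde x)=c-\cI(G(x,y))=M_f^g(x,y).
\]

Write $\cP=\{p\in L:\ h_1(p)\ge0,\dots,h_R(p)\ge0\}$, where $L$ is an affine subspace and the $h_r$ are affine functions. For each $y$, the affine function $c-\langle q_{\cI_y},p\rangle$ is non-negative on the non-empty polyhedron $\cP$. By Farkas' lemma, there are $\mu_0(y),\dots,\mu_R(y)\ge0$ such that
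\[
c-\langle q_{\cI_y},p\rangle=\mu_0(y)+\sum_{r=1}^R\mu_r(y)\,h_r(p)\qquad\text{for all }p\in L .
\]
Substituting $p=p_{\tilde x}\in\cP$ writes $M_f^g$ as a sum of $R+1$ products of a non-negative function of $x$ with a non-negative function of $y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Let $f=c-\cI$. It takes values in $[0,1]$, so $\|f\|_2\le1$. Also $\eta\le1$, because $\SA_d(\cI)\le1$. Let $\pE$ be a degree-$d$ pseudoexpectation with $\pE[\cI]\ge c+\eta$. For every $0<\eta'<\eta$ we have $\pE[f+\eta']<0$, and hence $\degp(f+\eta')\ge d+1$.

Let $m=\lfloor N/(2n)\rfloor\ge600$ and $g=\Ind_m$, so that $n|\cY|=2mn\le N$. If $R$ is the size of the relaxation, Lemma~\ref{lem:plant} and Theorem~\ref{thm:lift} give
\[
R+1\ge\nnr(M_f^g)\ge(\eta')^2\,(m/144)^{d+1}.
\]
Since $m\ge\frac{600}{601}\cdot\frac N{2n}$, we have $m/144\ge N/(300n)$. Letting $\eta'\to\eta$ completes the proof.
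\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
The upper bound is the size of the Sherali-Adams relaxation of degree $d_c(N)$. For the lower bound, let $n=\lfloor N/1200\rfloor$ and $D=d_{c+\eta}(n)$. If $D=k$, the claimed bound is at most $0$. Otherwise, some instance on $n$ variables has $\opt(\cI)\le s$ and $\SA_{D-1}(\cI)>c+\eta$. Theorem~\ref{thm:csp} with $d=D-1$ then gives $R_c(N)\ge\eta^24^D-1$.
\end{proof}

For Corollary~\ref{cor:exp} we need the following known gaps. They are due to Grigoriev and Schoenebeck for MAX-3XOR and MAX-3SAT, and to Benabbas, Georgiou, Magen and Tulsiani in general.

\begin{fact}[\cite{Gri01,Sch08,BGMT12}]\label{fact:sa}
Let $P:\on^k\to\{0,1\}$ be pairwise independent and let $\epsilon>0$. There is $\delta>0$ such that, for all sufficiently large $n$, some instance $\cI$ on $n$ variables, with constraints applied to literals, satisfies $\opt(\cI)\le|P^{-1}(1)|/2^k+\epsilon$ and $\SA_{\lfloor\delta n\rfloor}(\cI)\ge1-\epsilon$.
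\end{fact}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
Let $\rho=|P^{-1}(1)|/2^k$, $\eta=(1-c)/2$ and $n=\lfloor N/1200\rfloor$. Apply Fact~\ref{fact:sa} with $\epsilon=\min(s-\rho,\eta)$. For large $N$, it gives an instance with $\opt(\cI)\le s$ and $\SA_{\lfloor\delta n\rfloor}(\cI)\ge1-\eta=c+\eta$. By Theorem~\ref{thm:csp}, every LP relaxation achieving a $(c,s)$-approximation has size at least $\eta^24^{\delta n}-1=2^{\Omega(N)}$. The degree-$N$ Sherali-Adams relaxation is exact and has size $2^N$.

A relaxation with integrality gap at most $\kappa$ achieves a $(\kappa s,s)$-approximation whenever $\kappa s\le1$. If $1\le\kappa<1/\rho$, we can choose $s>\rho$ with $\kappa s<1$, and the lower bound applies. The predicates of MAX-3SAT and MAX-3XOR are pairwise independent, with $\rho=7/8$ and $\rho=1/2$ respectively.
\end{proof}

\end{document}
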